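\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\ot}{\otimes}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\stage}[1]{\medskip\noindent{\bf #1. }}

\title[Classification of twisting $2$-cocycles]{The classification of twisting
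$2$-cocycles on the standard quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the counital $2$-cocycles on the standard quantum group $\CC_q[G]$ of any
connected reductive group $G$, for every $q$ which is not a root of unity and for all but
finitely many roots of unity. Their gauge classes are in bijection with the pairs formed
by a Belavin-Drinfeld triple and a compatible alternating bicharacter of the weight
lattice, and each class is represented by an explicit finite product. In particular we
determine, for all $n$ and a similar range of $q$, the Hecke symmetries on $\CC^n$ whose
exterior algebra has the classical dimensions.
\end{abstract}

\maketitle

\section{Introduction}

The usual way to obtain new quantum groups from the standard one, $\CC_q[G]$, is
Drinfeld's twisting~\cite{Dr}, in which the product is conjugated by a counital
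$2$-cocycle. The cocycles of Reshetikhin~\cite{Re}, which live on the maximal torus,
produce the multiparameter quantum groups, but not such examples as that of Cremmer and
Gervais~\cite{CG}. Hodges~\cite{Ho} found further cocycles, attached to those
Belavin-Drinfeld triples~\cite{BD} whose two sets of roots are disjoint. Jacobs and
Cornwell~\cite[Theorem~3.1]{JC} showed that a cocycle on the FRT bialgebra $A(R)$ arises
from every invertible matrix $F$ with
\[
F_{12}F_{23}=F_{23}F_{12},\quad R_{12}F_{23}F_{13}=F_{13}F_{23}R_{12},\quad
R_{23}F_{12}F_{13}=F_{13}F_{12}R_{23}.
\]
In this way they reached the Fronsdal-Galindo quantum groups and the Cremmer-Gervais
deformation of $GL(3)$, leaving open that of $GL(n)$ for $n>3$. Etingof, Schedler and
Schiffmann~\cite{ESS} then gave an explicit twist for every Belavin-Drinfeld triple; see
also~\cite{IO,Sch}.

These results construct cocycles. We are concerned with the converse problem of finding
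\emph{all} of them, on which much less has been known. When $q=e^{\hbar}$ is formal,
quantisation theory~\cite{EK} relates the question to classical $r$-matrices
(see~\cite{KPS}). Fronsdal and Galindo~\cite{FG,Fr} studied infinitesimal and formal
deformations of the multiparameter $R$-matrices, and met the Belavin-Drinfeld conditions
there. Neither approach applies to an arbitrary cocycle at a numerical value of $q$, which
need not belong to a family regular at $q=1$ or passing through a Reshetikhin cocycle. For
numerical $q$ the case of $SL(2)$ follows from work of Bichon~\cite{Bi}, and the quantum
groups of type $GL(3)$ and $SL(3)$ were listed by Ewen and Ogievetsky~\cite{EO} and by
Ohn~\cite{Ohn}. In arbitrary rank, Neshveyev and Tuset~\cite{NT} classified the
\emph{invariant} cocycles. Neshveyev and Yamashita~\cite{NY} proved that for real $q>0$,
$q\ne1$, the \emph{unitary} cocycles all come from the torus, using operator algebras in
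an essential way. We know of no earlier classification in arbitrary rank without such a
hypothesis.

We solve this problem here. The results are as follows.
\begin{itemize}
\item If $q$ is not a root of unity, every $2$-cocycle on $\CC_q[G]$ is gauge equivalent
to exactly one explicit cocycle $\chi_{\tau,p}$, where $\tau$ is a Belavin-Drinfeld triple
and $p$ is a compatible system of parameters.
\item The same is true at all but finitely many roots of unity. Exceptional values do
occur, and we do not determine them.
\item For all but finitely many $q$, the exceptions again being roots of unity, every
Hecke symmetry on $\CC^n$ with an exterior algebra of classical size is obtained from one
of these cocycles by a change of basis.
\end{itemize}
The formula for $\chi_{\tau,p}$ is that of~\cite{ESS}, rewritten for numerical parameters.
What is new is that the list is complete and has no repetitions.

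Section~2 fixes notation and recalls the Reshetikhin twists. Section~3 contains the main
theorem and its proof, apart from three longer arguments which are placed in appendices.
In Appendix~A we show that the square of the twisted antipode always singles out highest
weight vectors. The corresponding operator also governs the unitary case~\cite{NY}, but
our argument is arithmetic. These vectors allow us to bring any cocycle to a triangular
normal form, by means of intertwiners of the kind used in~\cite{NT} and in the theory of
dynamical quantum groups~\cite{EV}. In Appendix~B we show that the normal form degenerates
to a Reshetikhin cocycle, using ideas from the theory of coideal subalgebras~\cite{HK}. It
is then determined by its linear terms. Appendix~C deals with roots of unity. The
consequences for $GL(n)$ are drawn in Section~4.

\section{Standard quantum groups and Reshetikhin twists}

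Let $G$ be a connected complex reductive group, with maximal torus $H$, weight lattice
$X$, Weyl group $W$ and simple roots $\al_i$, $i\in I$. We write $X^+$ for the dominant
weights, $Q^+$ for the sums of simple roots and $2\rho$ for the sum of the positive roots,
and we regard $H$ as the group of characters of $X$. Fix a $W$-invariant positive definite
rational form on $X\ot\QQ$ with $(\al_i,\al_i)\in2\ZZ$. Unless we say otherwise,
$q\in\CC^\times$ is not a root of unity. We fix a logarithm of $q$ and put
$q_i=q^{(\al_i,\al_i)/2}$ and $K_\mu=q^{(\mu,\cdot)}\in H$.

Let $U$ be the quantised enveloping algebra, with its Cartan part $U^0$ enlarged to the
group algebra of the abstract group $H$. The elements of $H$ are group-like, and
\begin{gather*}
\Delta(E_i)=E_i\ot K_{\al_i}+1\ot E_i,\qquad \Delta(F_i)=F_i\ot1+K_{\al_i}^{-1}\ot F_i,\\
[E_i,F_j]=\delta_{ij}(K_{\al_i}-K_{\al_i}^{-1})/(q_i-q_i^{-1}).
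\end{gather*}
Let $\cC$ be the category of finite dimensional $U$-modules $V=\bigoplus_{\mu\in X}V[\mu]$.
It is semisimple, and its simple objects $V_\la$, $\la\in X^+$, have the classical
characters. We fix a highest weight vector $v_\la\in V_\la$, and let $\xi_\la$ be the
covector with $\xi_\la(v_\la)=1$ which kills the other weight spaces. For standard facts
we refer to~\cite{Ja,L1}. In particular, given $V$ and $\mu$, the maps
\begin{equation}\label{prv}
\begin{aligned}
\Hom(V_{\nu+\mu},V\ot V_\nu)&\to V[\mu],&\Phi&\mapsto(1\ot\xi_\nu)\Phi v_{\nu+\mu},\\
\Hom(V_\nu\ot V,V_{\nu+\mu})&\to V[\mu]^*,&\Psi&\mapsto\xi_{\nu+\mu}\Psi(v_\nu\ot\cdot\,)
\end{aligned}
\end{equation}
are bijective when $\nu$ is sufficiently dominant.

The matrix coefficients of $\cC$ form the co-quasitriangular Hopf algebra $\CC_q[G]$. Its
dual $\cU$ is the algebra of natural endomorphisms of the spaces $V$, and contains $U$.
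Likewise a bilinear form on $\CC_q[G]$ is a natural endomorphism of the spaces $V\ot V'$,
and convolution corresponds to composition. The \emph{first legs} of such an operator are
the elements of $\cU$ obtained by applying a matrix coefficient in the second factor;
second legs are defined similarly.

\begin{defn}\label{twdef}
An invertible bilinear form $\chi$ on $\CC_q[G]$ is a \emph{counital $2$-cocycle} if
$J=\chi^{-1}$ satisfies $(\epsilon\ot1)J=(1\ot\epsilon)J=1$ and
\begin{equation}\label{tw}
(\Delta\ot1)(J)\,J_{12}=(1\ot\Delta)(J)\,J_{23}.
\end{equation}
We call $J$ a \emph{twist}. Two twists, or their cocycles, are \emph{gauge equivalent} if
$J'=\Delta(u)J(u\ot u)^{-1}$ for some invertible $u\in\cU$.
\end{defn}

This is the notion of cocycle used in~\cite{JC}. The twisted coproduct of $\cU$ and the
twisted $R$-matrix are $\Delta_J=J^{-1}\Delta J$ and $\cR_J=J_{21}^{-1}\cR J$.

\begin{remark}\label{fib}
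A twist makes the forgetful functor on $\cC$ into a fibre functor $F_J$, with tensor
structure $J:F_J(V)\ot F_J(V')\to F_J(V\ot V')$. Gauge transformations are the
isomorphisms of these tensor functors, and every fibre functor $F$ with
$\dim F(V)=\dim V$ arises in this way.

The pairings $\ev(\psi\ot x)=\psi(x)$ and $\ev'(x\ot\psi)=\psi(K_{2\rho}x)$, for $x\in V$
and $\psi\in V^*$, are morphisms in $\cC$. They remain non-degenerate after any fibre
functor is applied, so there is a unique $g=g_J\in\cU$ with
\begin{equation}\label{gdef}
\ev' J(x\ot\psi)=\ev J(\psi\ot gx).
\end{equation}
This is the image of the pivotal structure of $\cC$. It is a tensor automorphism of $F_J$,
it is respected by gauge transformations, and
\begin{equation}\label{gtr}
\tr_V g=\tr_V K_{2\rho},
\end{equation}
since both sides are the composite of $\ev'$ with the coevaluation.
\end{remark}

\begin{ex}\label{resh}
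Let $p:X\times X\to\CC^\times$ be an alternating bicharacter. Fix a basis $x_1,x_2,\dots$
of $X$ once and for all. Let $\omega=\omega_p$ be the bicharacter with
$\omega(x_a,x_b)=p(x_a,x_b)$ for $a<b$ and $\omega(x_a,x_b)=1$ otherwise, so that
$p=\omega\,\omega_{21}^{-1}$. Acting on weight spaces, $\omega$ is a twist, the
\emph{Reshetikhin twist}, and $g_\omega=K_{2\rho}$. Put $\Delta_p=\omega^{-1}\Delta\omega$
and
\[
\kappa(\mu,\nu)=q^{(\mu,\nu)}p(\mu,\nu),\qquad k_\beta=\kappa(\cdot,\beta),\qquad
l_\beta=\kappa(\beta,\cdot)^{-1},
\]
writing $k_i,l_i$ when $\beta=\al_i$. As $\kappa(\beta,\beta)=q^{(\beta,\beta)}$, the
homomorphisms $\beta\mapsto k_\beta$ and $\beta\mapsto l_\beta$ from $X$ to $H$ are
injective. The elements
\[
e_i=E_i\,\omega(\cdot,\al_i),\qquad
f_i=(q_i-q_i^{-1})\,\omega(\al_i,\al_i)\,F_i\,\omega(\al_i,\cdot)^{-1}
\]
satisfy
\[
\Delta_p(e_i)=e_i\ot k_i+1\ot e_i,\quad \Delta_p(f_i)=f_i\ot1+l_i\ot f_i,\quad
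[e_i,f_j]=\delta_{ij}(k_i-l_i).
\]
They generate subalgebras $U^+$ and $U^-$, with $U\cong U^-\ot U^0\ot U^+$.

The $R$-matrix is $\cR_\omega=\kappa P$, where $P=1+\sum_ie_i\ot f_i+\cdots$ is the
conjugate by $\omega$ of the usual quasi-$R$-matrix. It is the canonical element of a
non-degenerate pairing between the weight spaces $U^+_\beta$ and $U^-_{-\beta}$. Let
$P^k_{13}$ and $P^l_{13}$ be obtained from $P_{13}$ by inserting $k_\beta$, respectively
$l_\beta$, in the middle of each term from $U^+_\beta\ot U^-_{-\beta}$. The axioms for
$\cR_\omega$ become
\begin{gather}
(\Delta_p\ot1)P=P^k_{13}P_{23},\qquad(1\ot\Delta_p)P=P^l_{13}P_{12},\label{cop}\\
P_{12}P^k_{13}P_{23}=P_{23}P^l_{13}P_{12}.\label{yb}
\end{gather}
For $x\in U^+$ define $\partial_ix\in U^+$ by
$\Delta_p(x)=1\ot x+\sum_ie_i\ot k_i\,\partial_ix+\cdots$. Then \eqref{cop} gives
$\langle f_iy,x\rangle=\langle y,\partial_ix\rangle$. Hence \emph{an element of $U^+$
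killed by all the $\partial_i$ is a scalar}. The same holds for $y\in U^-$, with the terms
of $\Delta_p(y)$ whose second factor is $f_i$.
\end{ex}

An element $\omega_p\Theta$ is a twist exactly when $\Theta$ is a twist for $\Delta_p$.
The maps \eqref{prv} remain bijective when tensor products are formed with $\Delta_p$.

\section{The classification of twisting $2$-cocycles}

\begin{defn}
A \emph{Belavin-Drinfeld triple} is a bijection $\tau:I_1\to I_0$ between subsets of $I$
which has no cycles and satisfies $(\al_{\tau i},\al_{\tau j})=(\al_i,\al_j)$. A
\emph{Belavin-Drinfeld pair} $(\tau,p)$ consists of a triple and an alternating
bicharacter $p$ of $X$ with
\begin{equation}\label{bd}
p(\mu,\al_j-\al_{\tau j})=q^{(\mu,\al_j+\al_{\tau j})}\qquad(\mu\in X,\ j\in I_1).
\end{equation}
Equivalently, $k_{\tau j}=l_j$ for all $j\in I_1$.
\end{defn}

Since $\tau$ has no cycles, the vectors $\al_j-\al_{\tau j}$ are linearly independent.
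Since it is isometric, the exponents in \eqref{bd} are skew-symmetric on their span, and
so extend to a skew form on $X\ot\QQ$. Thus \eqref{bd} always has a solution. Its
solutions form a coset of the group of alternating bicharacters of
$X/\sum_j\ZZ(\al_j-\al_{\tau j})$, a group which may be disconnected.

The relations $k_{\tau j}=l_j$, together with $l_i(\al_j)=k_j(\al_i)^{-1}$, imply that
\begin{equation}\label{iso}
k_{\tau i}(\al_{\tau j})=l_i(\al_{\tau j})=k_{\tau j}(\al_i)^{-1}=l_j(\al_i)^{-1}
=k_i(\al_j)\qquad(i,j\in I_1).
\end{equation}
Consider the substitutions $\tau:e_j\mapsto e_{\tau j}$ and
$\bar\tau:f_{\tau j}\mapsto f_j$, the remaining generators being sent to $0$. The pairing
of two words is computed by the $\partial_i$, and involves only the numbers $k_i(\al_j)$
for the letters which occur. So by \eqref{iso} the two substitutions are adjoint. By
non-degeneracy they define algebra endomorphisms of $U^+$ and $U^-$, and
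\[
P^{(m)}:=(\tau^m\ot1)P=(1\ot\bar\tau^m)P.
\]
This equals $1$ for $m\ge r:=|I|$. We put
\begin{equation}\label{form}
\Theta_\tau=P^{(1)}P^{(2)}\cdots P^{(r)},\qquad J_{\tau,p}=\omega_p\Theta_\tau,\qquad
\chi_{\tau,p}=J_{\tau,p}^{-1}.
\end{equation}
When $q$ is a root of unity, $\CC_q[G]$ means the specialisation of Lusztig's integral
form. Definition~\ref{twdef} still applies, and \eqref{form} specialises, as we explain in
Appendix~C.

\begin{thm}\label{main}
There is a finite set $\cE$ of roots of unity, depending on $G$ and the chosen form, such
that for every $q\in\CC^\times\setminus\cE$ the map $(\tau,p)\mapsto\chi_{\tau,p}$ is a
bijection from the set of Belavin-Drinfeld pairs onto the set of gauge equivalence classes
of counital $2$-cocycles on $\CC_q[G]$.
\end{thm}

For the rest of this section $q$ is not a root of unity. We begin with existence, which
for formal $q$ is due to~\cite{ESS}; see also~\cite{IO}.

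\begin{prop}\label{exist}
For every Belavin-Drinfeld pair, $J_{\tau,p}$ is a twist.
\end{prop}

\begin{proof}
Invertibility and the counit conditions are clear. For $a,b\ge1$ put $A_a=P^{(a)}_{12}$,
$A'_b=P^{(b)}_{23}$ and
\[
Z_{a,b}=(\tau^{a-1}\ot1\ot\bar\tau^{b})P^k_{13}=(\tau^{a}\ot1\ot\bar\tau^{b-1})P^l_{13}.
\]
The two expressions agree because $k_{\tau j}=l_j$, and $Z_{a,b}=1$ for $a+b>r$. From
\eqref{cop} we obtain $(\Delta_p\ot1)P^{(m)}=Z_{1,m}A'_m$ and
$(1\ot\Delta_p)P^{(m)}=Z_{m,1}A_m$. Applying $\tau^a\ot1\ot\bar\tau^b$ to \eqref{yb} gives
\[
A_a\,Z_{a+1,b}A'_b=A'_bZ_{a,b+1}\,A_a.
\]
So $M_a=Z_{a,1}A'_1\cdots Z_{a,r}A'_r$ satisfies $M_aA_a=Z_{a,1}A_aM_{a+1}$, and therefore
\[
M_1A_1\cdots A_r=Z_{1,1}A_1\cdots Z_{r,1}A_r\,M_{r+1}.
\]
As $M_{r+1}=A'_1\cdots A'_r$, this is the twist equation for $\Theta_\tau$ and $\Delta_p$.
\end{proof}

\begin{defn}
A twist is \emph{normal} if it has the form $\omega_p\Theta$, where
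\[
\Theta=1+\sum_{\beta,\gamma\in Q^+\setminus0}\Theta_{\beta\gamma},\qquad
\Theta_{\beta\gamma}\in U^+_\beta\ot U^-_{-\gamma}.
\]
The \emph{total weights} of $\Theta$ are the differences $\beta-\gamma$ with
$\Theta_{\beta\gamma}\ne0$. A normal twist is \emph{positive} if all its total weights are
strictly positive for some total order on the group $X$.
\end{defn}

By a \emph{grading} of $F_J$ we mean a natural $\ZZ$-grading of the spaces $F_J(V)$ which
is compatible with the tensor structure. We may view it as a one-parameter group of
automorphisms. Let $h:X\to\ZZ$ be linear and positive on the simple roots. A grading is
\emph{regular of type $h$} if
\[
\dim F_J(V)_n=\sum_{h(\mu)=n}\dim V[\mu]\qquad\text{for all $V$ and $n$}.
\]
In that case the top degree of $F_J(V_\la)$ is a line, and so is the space of covectors
which kill all lower degrees. We call these the \emph{top lines}. The lines $\CC v_\la$
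and $\CC\xi_\la$ are the \emph{standard lines}.

\begin{prop}\label{normal}
\textup{(i)} If $F_J$ has a regular grading of type $h$, then there is a gauge
transformation from $J$ to a normal twist which takes the top lines to the standard lines.
It takes the grading to the one in which $V[\mu]$ has degree $h(\mu)$.

\textup{(ii)} If a gauge transformation $u$ between normal twists $\omega_p\Theta$ and
$\omega_{p'}\Theta'$ preserves the standard lines, then $p=p'$ and $u\in H$.
\end{prop}

\begin{proof}
Let $\iota:V_{\la+\mu}\to V_\la\ot V_\mu$ and $\pi:V_\la\ot V_\mu\to V_{\la+\mu}$ denote
the morphisms which match $v_{\la+\mu}$ with $v_\la\ot v_\mu$. For $x\in V[\mu]$ let
$\Phi^x_\nu$ correspond to $x$ under \eqref{prv}. Observe that a normal twist satisfies
\begin{equation}\label{N}
\Theta(v_\la\ot x)=v_\la\ot x,\qquad(1\ot\xi_\la)\Theta=1\ot\xi_\la.
\end{equation}

We prove (ii) first. Let $uv_\la=c(\la)v_\la$. Evaluating on $v_\la\ot v_\mu$ gives
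$c(\la+\mu)\omega_p(\la,\mu)=\omega_{p'}(\la,\mu)c(\la)c(\mu)$. So $p=p'$, and $c$ extends
to an element of $H$. After composing with its inverse we may assume that $u$ fixes every
$v_\la$ and $\xi_\la$. Then for $\Phi=\Phi^x_\nu$, formed with $\Delta_p$, we have by
\eqref{N}
\[
ux=(1\ot\xi_\nu)(u\ot u)\Theta^{-1}\Phi v_{\nu+\mu}
=(1\ot\xi_\nu)\Theta'^{-1}\Phi\,uv_{\nu+\mu}=x.
\]

The proof of (i) has three stages.

\stage{1} Choose $\bar v_\la$ and $\bar\xi_\la$ on the top lines, with
$\bar\xi_\la(\bar v_\la)=1$ and $\bar v_0=1$. By comparing degrees,
$J(\bar v_\la\ot\bar v_\mu)=c(\la,\mu)\,\iota\bar v_{\la+\mu}$, where $c$ is a $2$-cocycle
on the monoid $X^+$. Its commutator $c\,c_{21}^{-1}$ extends to an alternating bicharacter
$p$ of $X$. The cocycle $c/\omega_p$ is symmetric, so it defines a commutative
cancellative extension of $X^+$ by $\CC^\times$. The group of fractions of this extension
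is an abelian extension of $X$, and therefore splits. Thus we can rescale the $\bar v_\la$
and $\bar\xi_\la$ so that $c=\omega_p$.

From now on tensor products in $\cC$ are formed with $\Delta_p$. We let $F$ be the fibre
functor with tensor structure $\omega_p^{-1}J$, and use this structure to identify
$F(V\ot V')$ with $F(V)\ot F(V')$. We then have
\begin{equation}\label{sys}
F(\iota)\bar v_{\la+\mu}=\bar v_\la\ot\bar v_\mu,\qquad
\bar\xi_{\la+\mu}F(\pi)=\bar\xi_\la\ot\bar\xi_\mu.
\end{equation}
The second identity follows from the first, since the top degree is a line.

\stage{2} Define $u:V\to F(V)$ by
\[
ux=(1\ot\bar\xi_\nu)F(\Phi^x_\nu)\bar v_{\nu+\mu}\qquad(x\in V[\mu],\ \nu\text{ large}).
\]
By the uniqueness in \eqref{prv} we have, for a weight vector $z\in V\ot V_\la$,
\[
\Phi^x_{\nu+\nu'}=(1\ot\pi)(\Phi^x_\nu\ot1)\iota,\qquad
\Phi^{v_\la\ot x}_\nu=(1\ot\Phi^x_\nu)\iota,\qquad
\Phi^{(1\ot\xi_\la)z}_{\la+\nu}=(1\ot\pi)\Phi^z_\nu.
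\]
Together with \eqref{sys}, the first of these shows that $u$ is independent of $\nu$. It
is natural in $V$, and it is the identity on the trivial module. The other two identities
give
\begin{equation}\label{uprop}
u(v_\la\ot x)=\bar v_\la\ot ux,\qquad(1\ot\bar\xi_\la)u=u(1\ot\xi_\la).
\end{equation}
In particular $uv_\la=\bar v_\la$ and $\bar\xi_\la u=\xi_\la$.

Let $x\in V$ have a non-zero component of weight $\mu$. By \eqref{prv} there is
$\Psi:V_\nu\ot V\to V_{\nu+\mu}$ with $\xi_{\nu+\mu}\Psi(v_\nu\ot x)\ne0$. Then
\[
\bar\xi_{\nu+\mu}F(\Psi)(\bar v_\nu\ot ux)=\bar\xi_{\nu+\mu}\,u\,\Psi(v_\nu\ot x)
=\xi_{\nu+\mu}\Psi(v_\nu\ot x)\ne0.
\]
So $u$ is injective, and hence bijective. By construction $uV[\mu]$ has degree $h(\mu)$.
Transporting the tensor structure along $u$, we obtain a twist $\omega_p\Theta$ equivalent
to $J$, and \eqref{uprop} says that it satisfies \eqref{N}.

\stage{3} It remains to see that \eqref{N} implies normality. Apply the twist equation to
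$v_\la\ot x\ot y$. We find that every first leg $z$ of $\Theta$ satisfies
\[
\Delta_p(z)(v_\la\ot x)=v_\la\ot zx.
\]
The weight components of $z$ have the same property, and so does every element of $U^+$.
Suppose that $z$ has weight $\beta$. The covector $\xi_\nu$ is a lowest weight vector of
$V_\nu^*$, so for large $\nu$ there is a unique $z_\nu\in U^+_\beta$ with
$z\xi_\nu=z_\nu\xi_\nu$. (If $\beta\notin Q^+$ then $z_\nu=0$.) Hence $z-z_\nu$ kills
$v_\la\ot\xi_\nu$ for every $\la$. By \eqref{prv} and duality, any given weight vector of
any module is the image of some $v_\la\ot\xi_\nu$ under a morphism, once $\nu$ is large
enough. So it too is killed by $z-z_\nu$. Taking this vector to be a fixed $\xi_{\nu_0}$
shows that $z_\nu$ is eventually constant. Therefore $z\in U^+_\beta$.

In the same way, composing the twist equation with $1\ot1\ot\xi_\la$ shows that the second
legs satisfy $(1\ot\xi_\la)\Delta_p(z)=z(1\ot\xi_\la)$. The transposed argument, based on
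the second map in \eqref{prv}, puts their weight components in $U^-$. Finally, \eqref{N}
shows that the only component of $\Theta$ with $\beta=0$ or $\gamma=0$ is $1$.
\end{proof}

By (ii), an automorphism of a normal twist which preserves the standard lines lies in $H$.
A grading which preserves them is therefore given by a linear function on $X$.

Now fix a homomorphism $\ell:\CC^\times\to\QQ$ with $\ell(q)=1$. Assign the degree
$\ell(z)$ to the generalised eigenspace of $g_J$ with eigenvalue $z$. The next two results
are proved in Appendices~A and~B.

\begin{prop}\label{grading}
For every twist $J$ this is a regular grading of $F_J$, of type $(2\rho,\cdot)$. We call
it the \emph{canonical grading}.
\end{prop}

\begin{prop}\label{positive}
A normal twist is positive if its canonical grading gives $V[\mu]$ the degree
$(2\rho,\mu)$ for all $V$ and $\mu$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main} when $q$ is not a root of unity]
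By Propositions~\ref{normal}, \ref{grading} and~\ref{positive}, any twist is equivalent to
a positive normal twist $\omega_p\Theta$ with $(2\rho,\beta)=(2\rho,\gamma)$ whenever
$\Theta_{\beta\gamma}\ne0$. Call this common integer the degree of $\Theta_{\beta\gamma}$,
and fix an order on $X$ which makes the total weights positive.

\stage{1} Let $a_{ij}$ be the coefficient of $e_i\ot f_j$ in $\Theta$, and call $(i,j)$
\emph{resonant} if $k_i=l_j$. In a resonant pair each index determines the other. Put
$\tau j=i$ whenever $(i,j)$ is resonant and $a_{ij}\ne0$. This partial bijection has no
cycles, because $\al_{\tau j}>\al_j$. It is isometric by \eqref{iso}, because
$k_i(\al_j)k_j(\al_i)=q^{2(\al_i,\al_j)}$. So $(\tau,p)$ is a Belavin-Drinfeld pair. As
the $\al_{\tau j}-\al_j$ are independent, conjugation by an element of $H$ makes every
$a_{\tau j,j}$ equal to $1$.

The total weights of $\Theta_\tau$ are non-empty sums of the vectors $\al_{\tau j}-\al_j$,
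so they are positive for the same order. Its components also satisfy
$(2\rho,\beta)=(2\rho,\gamma)$. The coefficient of $e_i\ot f_j$ in $\Theta_\tau$ is $1$ if
$i=\tau^mj$ for some $m\ge1$, and is $0$ otherwise. Thus $\Theta$ and $\Theta_\tau$ have
the same coefficients at all resonant pairs.

\stage{2} Suppose that $\Theta\ne\Theta_\tau$. Let $d$ be the least degree occurring in
$\Theta-\Theta_\tau$, let $\delta$ be the least total weight occurring in that degree, and
let $D\ne0$ be the corresponding part. Subtract the two twist equations. Keep only the
terms of total weight $\delta$ whose first and third factors have degree at most $d$ in
absolute value. The difference can contribute to these only through its part of degree
$d$. By positivity, it can do so only when multiplied by the constant term of $\Theta$ or
$\Theta_\tau$. We are left with
\begin{equation}\label{lin}
(\Delta_p\ot1)D+D_{12}=(1\ot\Delta_p)D+D_{23}.
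\end{equation}
In every term here except the first, the first factor has degree $0$ or $d$. Hence
$(\partial_i\ot1)D=0$ whenever $(2\rho,\al_i)<d$. If $\beta$ is not simple, this applies
to every $\al_i$ occurring in $\beta$, and so $D_{\beta\gamma}=0$ by Example~\ref{resh}.
Likewise $D_{\beta\gamma}=0$ if $\gamma$ is not simple. So $D=\sum c_{ij}e_i\ot f_j$, and
\eqref{lin} reads $c_{ij}(k_i-l_j)=0$. Since $c_{ij}=0$ at the resonant pairs, $D=0$. This
contradiction shows that $\Theta=\Theta_\tau$.

\stage{3} Finally we separate the twists $J_{\tau,p}$. The function $(2\rho,\cdot)$ is a
grading of the corresponding fibre functor. The element $g$ commutes with all
automorphisms, so it preserves the standard lines and lies in $H$. Take $x$ and $\psi$ of
opposite weights in \eqref{gdef}. Only the part of $\Theta_\tau$ of total weight $0$
contributes, and this part is $1$. Hence $g=K_{2\rho}$.

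A gauge transformation from $J_{\tau,p}$ to $J_{\tau',p'}$ therefore commutes with
$K_{2\rho}$, and so preserves the standard lines. By Proposition~\ref{normal}(ii), $p=p'$
and $\Theta_{\tau'}$ is conjugate to $\Theta_\tau$ under $H$. Comparing the coefficients
at resonant pairs gives $\tau=\tau'$.
\end{proof}

\begin{remark}
The last stage also shows that the characters of the twisted Hopf algebra, which are the
automorphisms of the fibre functor, form the group of all $t\in H$ with
$t(\al_{\tau j})=t(\al_j)$ for $j\in I_1$.
\end{remark}

\section{Hecke symmetries for $GL(n)$ and beyond}

Let $G=GL(n)$, with the usual orthonormal basis $\varepsilon_1,\dots,\varepsilon_n$ of
$X$. Write $\hat R_{\tau,p}$ for the braiding of $\CC^n\ot\CC^n$ defined by $\cR_J$, where
$J=J_{\tau,p}$. For formal parameters these matrices are computed in~\cite{ESS,Sch}.

A \emph{Hecke symmetry} on $\CC^n$ is a solution $\hat R$ of the braid relation which
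satisfies $(\hat R-q)(\hat R+q^{-1})=0$ and is closed, meaning that the operator
$V^*\ot V\to V\ot V^*$ obtained from it by partial transposition is invertible. Its
exterior algebra is the quotient of the tensor algebra by the image of $\hat R+q^{-1}$. We
call $\hat R$ \emph{classical} if this algebra has dimension $\binom nk$ in degree $k$ for
$k\le n+1$.

\begin{cor}
For each $n$ there is a finite set of roots of unity such that, for all $q$ outside this
set, every classical Hecke symmetry on $\CC^n$ becomes one of the $\hat R_{\tau,p}$ after
a change of basis of $\CC^n$.
\end{cor}

\begin{proof}
Suppose first that $q$ is not a root of unity. We use a theorem of Ph\`ung H\^o
Hai~\cite{Hai}. If two Hecke symmetries have the same $q$ and the same bi-rank (the
numbers of zeros and poles of the Hilbert series of the exterior algebra), then there is a
monoidal equivalence between the comodule categories of their Hopf algebras which matches
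the defining comodules and their braidings. Applied to $\hat R$ and the standard symmetry,
this gives a fibre functor on $\cC$ taking the braiding of the vector representation to
$\hat R$. It preserves the dimensions of the exterior powers and of the inverse
determinant. These generate the representation ring, so it preserves all dimensions. Now
Remark~\ref{fib} and Theorem~\ref{main} apply.

For general $q$, the pairs $(q,\hat R)$ with $\hat R$ a classical Hecke symmetry form a
constructible set. So do the pairs with $\hat R$ conjugate to some $\hat R_{\tau,p}$,
since by Appendix~C the entries of these matrices are Laurent polynomials in $q$ and $p$.
The values of $q$ for which the conclusion fails thus form a constructible subset of
$\CC^\times$. It contains only roots of unity, and so is finite.
\end{proof}

\begin{ex}
Let $n\ge3$ and $\tau j=j-1$ for $1<j<n$. The solutions of \eqref{bd} are
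$p(\varepsilon_i,\varepsilon_j)=qc^{\,j-i}$ for $i<j$, with $c\in\CC^\times$ arbitrary.
These are the diagonal entries of the generalised Cremmer-Gervais matrix of~\cite{JC}. The
third parameter $\la$ of that matrix is not an invariant: it is removed by rescaling the
$i$th basis vector by a factor $\la^{\pm i^2/2}$. The product $\Theta_\tau$ has $n-2$
non-trivial factors. For $n=3$ its single factor has the off-diagonal entry found
in~\cite[Example~3.3]{JC}.
\end{ex}

\begin{remark}
A composite of twists is a twist. So for $q\notin\cE$ the double twists proposed
in~\cite[Section~4]{JC}, and their iterates, produce nothing beyond the $\chi_{\tau,p}$.
The composite simple root cocycles of~\cite[Section~3]{JC} might seem to fall outside our
list, since they link one simple root to several others. However, their constraints for
two different roots $\al_m$ and $\al_{m'}$ give $l_m=l_{m'}$, which is impossible unless
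$q$ is a root of unity.
\end{remark}

The set $\cE$ cannot be dispensed with. For $SL(2)$ there is only one Belavin-Drinfeld
pair, yet at $q=1$ there is also the Jordanian deformation~\cite{DMMZ}. Further
deformations of $GL(n)$ appear at cube roots of unity~\cite{FG}. Our argument gives no
bound for $\cE$, and it does not describe the cocycles at these values; for recent work at
$q=1$ see~\cite{Ge}. Nor does it settle the analogous question for the finite dimensional
small quantum groups, which is raised in~\cite{DEN}.

\appendix
\section{The canonical grading}

We prove Proposition~\ref{grading}. We use the theorem of Boyd~\cite{Bo} and
Smyth~\cite{Sm} that an integer Laurent polynomial in several variables with Mahler
measure $1$ is, up to a sign and a monomial, a product of cyclotomic polynomials evaluated
at monomials.

\stage{1} Let $\Lambda\subset\CC^\times$ be generated by $q$ and the eigenvalues of $g$ on
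all the $F_J(V)$. It is finitely generated, because the monoid $X^+$ is. Write
$\Lambda=\Lambda_t\times\Lambda_0$, with $\Lambda_t$ finite and $\Lambda_0$ free. The
multiplicities of the eigenvalues of $g$ define a ring homomorphism
$\theta:\ZZ[X]^W\to\ZZ[\Lambda]$. For each character $\eta$ of $\Lambda_t$ we obtain from
it $\theta_\eta:\ZZ[X]^W\to\CC[\Lambda_0]$.

The composite of $\theta_\eta$ with a unitary character of $\Lambda_0$ is evaluation at
some $t\in H$, and $|\tr_Vt|\le\dim V$ for all $V$. By Weyl's formulae,
$\sum_we^{nw\mu}$ is a signed sum of at most $|W|$ irreducible characters, whose
dimensions grow polynomially in $n$. So the power sums $\sum_wt(w\mu)^n$ grow at most
polynomially, which forces $|t(\mu)|\le1$. As this holds for $\pm\mu$, the character $t$
is unitary.

For $\mu\in X$ consider
\[
\prod_\eta\theta_\eta\Bigl(\prod_{w\in W}(z-e^{w\mu})\Bigr)\in\ZZ[\Lambda_0][z].
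\]
The coefficients are integral by Galois invariance. At every unitary character of
$\Lambda_0$ this polynomial is monic in $z$ and has all its roots on the unit circle. By
Jensen's formula its Mahler measure is $1$. Hence each of its roots in an algebraic
closure of $\CC(\Lambda_0)$ is a root of unity times a monomial $[a]$, with
$a\in\Lambda_0\ot\QQ$. Since $\ZZ[X]$ is integral over $\ZZ[X]^W$, we can extend
$\theta_\eta$ to $\ZZ[X]$ with values in this algebraic closure. We conclude that
\[
\theta_\eta(e^\mu)=\zeta_\eta(\mu)\,[a_\eta(\mu)],
\]
where $\zeta_\eta\in H$ has finite order and $a_\eta:X\to\Lambda_0\ot\QQ$ is linear. The
extension may be altered by any element of $W$.

\stage{2} Take $\eta$ to be trivial. Sending all monomials to $1$ gives
$\tr_V\zeta_\eta=\dim V$ for all $V$, so $\zeta_\eta=1$. Write $\ell a_\eta=(b,\cdot)$,
with $b\in X\ot\QQ$, which we may take to be dominant. Then the canonical grading, so far
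only a $\QQ$-grading, satisfies
\begin{equation}\label{a1}
\sum_n\dim F_J(V)_n\,z^n=\sum_\mu\dim V[\mu]\,z^{(b,\mu)}.
\end{equation}

Next take $\eta$ to be the inclusion $\Lambda_t\subset\CC^\times$, and evaluate at an
extension to $\Lambda_0\ot\QQ$ of the inclusion $\Lambda_0\subset\CC^\times$. This
computes the traces of $g$. By \eqref{gtr} the resulting point of $H$ is $W$-conjugate to
$K_{2\rho}$, and we may take it to be $K_{2\rho}$. Applying $\ell$ gives
$\ell a_\eta=(2\rho,\cdot)$. Thus
\begin{equation}\label{a2}
\sum_nc_n(V)\,z^n=\sum_\mu\dim V[\mu]\,\zeta_\eta(\mu)\,z^{(2\rho,\mu)},
\end{equation}
where $c_n(V)$ is a sum of $\dim F_J(V)_n$ roots of unity.

For $V=V_\la$ the highest powers of $z$ in \eqref{a1} and \eqref{a2} are $(b,\la)$ and
$(2\rho,\la)$. Hence $(2\rho,\la)\le(b,\la)$, and in particular
$(2\rho,2\rho)\le(b,2\rho)$. If $\la$ is a positive multiple of $b$, the leading
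coefficient of \eqref{a1} is $1$. The corresponding $c_n(V)$ is then non-zero, and so
$(b,b)=(2\rho,b)$. It follows that
\[
(b-2\rho,b-2\rho)=(2\rho,2\rho)-(b,2\rho)\le0.
\]
So $b=2\rho$, and \eqref{a1} is the assertion of the proposition. \qed

\section{Positivity of the normal form}

We prove Proposition~\ref{positive}. The following lemma can be extracted from the
classification of Heckenberger and Kolb~\cite{HK}. We give a direct proof along similar
lines.

\begin{lem}
Let $B\subset U$ be a subalgebra with $H\subset B$ and $\Delta(B)\subset B\ot U$. Then
there is a linear function $\phi:X\to\ZZ$ with the following properties. It is
non-negative on the weights of $B$. For every $\la$, the quotient $D_\la$ of $V_\la$ by
the weight spaces on which $\phi$ is not minimal is a simple $B$-module.
\end{lem}

\begin{proof}
We use the notation of Example~\ref{resh} with $p=1$, and put $B^\pm=B\cap U^\pm$. Since
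it contains $H$, the algebra $B$ is graded by weights.

We first show that $B=B^-U^0B^+$. Write a homogeneous $b\in B$ as a sum of terms $ytx$,
with $y\in U^-_{-\gamma}$, $t\in H$ and $x\in U^+_\beta$. The part of $\Delta(b)$ with
second factor in $U^0$ is $\sum ytx\ot tk_\beta$. So we may assume that $tk_\beta$ is the
same in all terms and, after multiplying by an element of $H$, that it is $1$. Take
$\beta$ of maximal height, and write the corresponding part of $b$ as
$\sum_ay_ak_\beta^{-1}x_a$, with both families linearly independent. The parts of
$\Delta(b)$ with second factor in $U^-_{-\gamma}U^0$ and in $U^0U^+_\beta$ are
\[
\sum_al_\gamma k_\beta^{-1}x_a\ot y_a\qquad\text{and}\qquad
\sum_ay_ak_\beta^{-1}\ot k_\beta^{-1}x_a.
\]
Hence all the $x_a$ and $y_a$ lie in $B$. We subtract this part of $b$ and repeat.

Next we recall that one of Lusztig's symmetries is an invertible $s_i\in\cU$ which
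normalises $U$, permutes the weight spaces by the $i$th simple reflection, and satisfies
$\Delta(s_i)=Y_i(s_i\ot s_i)$, where $Y_i^{\pm1}$ are power series in $E_i\ot F_i$
\cite[5.2, 5.3.4, 37.1]{L1}. So if $e_i\in B$, then $s_i^{-1}Bs_i$ again satisfies the
hypotheses. The conclusion is unaffected by such conjugations.

Fix a regular dominant $\la$. Among the conjugates of $B$ by products of the $s_i^{\pm1}$
which satisfy the hypotheses, replace $B$ by one with $\dim Bv_\la$ maximal. Suppose that
$e_i\in B$. Then $v_\la\in Bs_iv_\la$, so maximality gives $Bs_iv_\la=Bv_\la=B^-v_\la$.
Thus $B$ contains a positive power of $f_i$. Taking its coproduct shows that $f_i\in B$.

Let $I'=\{i:e_i\in B\}$, so that $f_i\in B$ for $i\in I'$. We claim that the weights of
$B^+$ lie in the span of the $\al_i$, $i\in I'$. If not, let $x\in B^+$ be a homogeneous
counterexample of least height. For $i\notin I'$ we have $\partial_ix=0$, since otherwise
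the coideal property would give $e_i\in B$. For $i\in I'$ the element $[x,f_i]\in B$ lies
in $k_i\,\partial_ix+l_iU^+$. Hence $\partial_ix\in B^+$, and it vanishes by minimality.
So $x=0$, and the claim follows.

Now choose $\phi$ with $\phi(\al_i)=0$ for $i\in I'$ and $\phi(\al_i)<0$ otherwise. It is
non-negative on the weights of $B$. Each $D_\la$ is already simple over the subalgebra
generated by $H$ and the $e_i,f_i$ with $i\in I'$.
\end{proof}

\stage{1} Let $J=\omega_p\Theta$ be any normal twist for which a linear function $h$,
positive on the simple roots, is a grading. Let $B_0$ be the space of second legs of
\[
L=\cR_J^{-1}=\Theta^{-1}P^{-1}\kappa^{-1}\Theta_{21}.
\]
Because of the grading each such leg is a finite sum, so $B_0\subset U$. The axioms for
$\cR_J$ show that $B_0$ is an algebra with $\Delta_J(B_0)\subset B_0\ot B_0$. It is
defined by the braiding of $F_J$, so gauge transformations respect it.

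Let $\psi$ be a lowest weight covector of a simple module with lowest weight $\mu$, and
put $t_\mu=\kappa(\mu,\cdot)^{-1}$. Then $(\psi\ot1)L=(\psi\ot t_\mu)\Theta_{21}$.
Evaluating on the lowest weight vector gives $t_\mu\in B_0$. These elements separate the
points of $X$. So $B_0$, and the algebra $B$ generated by $B_0$ and $H$, have the same
image in the endomorphisms of any $V\in\cC$. Evaluating on the other vectors, with $\mu$
sufficiently antidominant, shows that $B$ contains the first legs of $\Theta$. It
therefore contains those of $J^{\pm1}$. From $\Delta(b)=J\Delta_J(b)J^{-1}$ we deduce that
$\Delta(B)\subset B\ot U$. Let $\phi$ be given by the lemma.

We claim that $\phi\ge0$ on the total weights of $\Theta$. If not, take
$\Theta_{\beta\gamma}\ne0$ with $\phi(\beta-\gamma)<0$ and $h(\beta)$ minimal. Choose
$t=t_\mu$ with $t(\beta-\gamma)\ne1$. The element
\[
\Delta_J(t)(t\ot t)^{-1}=\Theta^{-1}\,(t\ot t)\Theta(t\ot t)^{-1}
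\]
lies in $B\ot B$. By minimality its component of weight $(\beta,-\gamma)$ is
$(t(\beta-\gamma)-1)\Theta_{\beta\gamma}\ne0$. This is impossible, as $\phi\ge0$ on the
weights of $B$.

\stage{2} Now let $J$ be as in the proposition, with $h=(2\rho,\cdot)$. The automorphism
$g$ preserves the standard lines, so $g\in H$. We argue by induction on the dimension of
the span of the total weights of $\Theta$.

Suppose that $\phi$ is strictly positive on some total weight. Let $\Theta^0$ be the part
of $\Theta$ on which $\phi$ vanishes. Taking the part of $\phi$-degree zero in the twist
equation shows that $\omega_p\Theta^0$ is a normal twist. Doing the same in \eqref{gdef}
shows that it has the same $g$. By induction it is positive for some order. Order $X$
first by $\phi$ and then by this order. Then $J$ is positive.

We may therefore assume that $\phi$ vanishes on all total weights, so that $\phi$ is a
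grading of $F_J$. We shall prove that $\Theta=1$. Let $N$ be an integer greater than
$2|h(\al)|$ for every root $\al$. The grading $h-N\phi$ is non-zero on all roots. It is
therefore regular, of type $h'=(h-N\phi)\circ w$ for some $w\in W$, and its top lines are
those of the extremal weights $w\la$. Let $J'=\omega_{p'}\Theta'$ be the corresponding
normal form, given by Proposition~\ref{normal}. The grading $\phi$ preserves the top
lines, so for $J'$ it becomes the linear function $\phi'=\phi\circ w$.

By the choice of $N$ we have $\phi'(\al_i)\le0$ for all $i$. Moreover, if $\phi'$ vanishes
on some simple root, then it vanishes on all the simple roots at which $h'$ is least. The
algebra $B_0'$ attached to $J'$ corresponds to $B_0$. So its weights have $\phi'\ge0$, and
it acts irreducibly on the $\phi'$-minimal quotients $D'_\la$. There are two cases.

\stage{3} Suppose that $\phi'(\al_i)<0$ for all $i$. By the first stage, the first legs of
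$\Theta'$ lie in the algebra generated by $B'_0$ and $H$. This forces $\Theta'=1$, and so
$g_{J'}=K_{2\rho}$. The top lines of the canonical grading are then the standard lines for
both $J$ and $J'$. Proposition~\ref{normal}(ii) gives $\Theta=1$.

\stage{4} Suppose that $\phi'$ vanishes on some simple root. We use the notation of
Example~\ref{resh} for $p'$. Let $d$ be the least value of $h'$ on the simple roots, and
let $I_d$ be the set of indices at which it is attained. The part of $\Theta'$ of degree
$d$ is $\sum_{i,j\in I_d}a_{ij}e_i\ot f_j$. In the twist equation, the coefficient of
$e_i$ in the first factor and $f_j$ in the third gives
\[
a_{ij}(k_i-l_j)+\sum_{m\in I_d}a_{im}a_{mj}(k_m-l_m)=0.
\]
With the diagonal matrices $k=(k_i)$ and $l=(l_i)$ this reads $(1+a)ka=al(1+a)$. Now
$\prod_{I_d}k_i\ne\prod_{I_d}l_i$, since their ratio is $K_\beta^2$ with
$\beta=\sum_{I_d}\al_i$. Taking determinants, we see that $a$ or $1+a$ is singular.

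On the other hand, let $\la$ be regular. The vectors $v_\la$ and $f_jv_\la$, $j\in I_d$,
remain linearly independent in the simple module $D'_\la$. For $L'=\cR_{J'}^{-1}$ we have
\[
L'(x\ot v_\la)=\Theta'^{-1}P^{-1}\kappa^{-1}(x\ot v_\la),\qquad
(1\ot\xi_\la)L'=(1\ot\xi_\la)\kappa^{-1}\Theta'_{21}.
\]
By the first formula, the component of degree $h'(\la)-d$ of any vector in $B'_0v_\la$ is
a combination of the vectors $\sum_j(\delta_{ij}+a_{ij})f_jv_\la$. Since $v_\la$ generates
$D'_\la$, the matrix $1+a$ is invertible. By the second formula, the restriction to this
degree of any covector in $\xi_\la B'_0$ is a combination of the covectors
$\sum_ia_{ij}\,\xi_\la e_i$. Since $\xi_\la$ generates the dual of $D'_\la$, the matrix
$a$ is invertible too. So this case cannot occur. \qed

\section{Roots of unity}

Let $\cO$ be Lusztig's form of the quantum coordinate ring over $\ZZ[v,v^{-1}]$, whose
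specialisation at $v=q$ is $\CC_q[G]$. It is a free module and a finitely generated
algebra. It is also the union of subcoalgebras $C_1\subset C_2\subset\cdots$, each spanned
by finitely many elements of the basis \cite[1.7, 1.8, 3.3]{L2}. We may assume that $C_1$
contains $1$ and generates $\cO$, and we use the same letters for specialisations.

\stage{1} The quasi-$R$-matrix is a sum of tensor products of monomials in the divided
powers $E_i^{(n)}$ and $F_i^{(n)}$, with coefficients in $\ZZ[v,v^{-1}]$
\cite[24.1.6]{L1}. The divided powers of $e_i$ differ from those of $E_i$ only by values
of $\omega_p$, and $\tau$ sends $e_j^{(n)}$ to $e_{\tau j}^{(n)}$ or to $0$. So the values
of $\chi_{\tau,p}^{\pm1}$ on basis elements are Laurent polynomials in $q$ and the numbers
$p(x_a,x_b)$. This defines $\chi_{\tau,p}$ for every $q$.

The solutions $(q,p)$ of \eqref{bd} form a diagonalisable group, which maps onto
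$\CC^\times$ by $(q,p)\mapsto q$. Hence those with $q$ not a root of unity are dense. By
Proposition~\ref{exist}, $\chi_{\tau,p}$ is a cocycle for every $q$.

\stage{2} We show that $\cO$ is finitely presented, following the proof
in~\cite[I.8]{BG} that $\CC_q[G]$ is noetherian. Let $t_{ab}$ be the matrix coefficients
of the comodule $C_1$ in a basis of weight vectors, with weights $\mu_a$. Put
$d(t_{ab})=(2\rho,\mu_a-\mu_b)$. The braiding of this comodule with itself
\cite[32.1.5]{L1} is triangular, with powers of $v$ on the diagonal. Take two generators
$t,t'$ with $d(t)\le d(t')$. The FRT relations express $tt'$ as a unit times $t't$, plus a
combination of products of two generators. In each such product the sum of the values of
$d$ is $d(t)+d(t')$, and one of the two values is less than $d(t)$.

Give each generator $t$ the degree $N_0-d(t)^2$, with $N_0$ large. The additional products
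then have lower degree than $tt'$. So the algebra defined by these relations has an
associated graded algebra whose generators commute up to units, and is noetherian. Its
quotient $\cO$ is therefore finitely presented. Consequently there is an integer $m$,
independent of $q$, such that $\CC_q[G]$ is generated by $C_1$ with relations of degree at
most $m$.

Choose $N$ with $C_1^m\subset C_N$. We claim that \emph{two cocycles which agree on
$C_N\ot C_N$ are gauge equivalent}. Put $A=\CC_q[G]$, and let ${}_\chi A$ be $A$ with the
product $\chi(a_{(1)},b_{(1)})a_{(2)}b_{(2)}$. Twisting is a monoidal equivalence of
categories of left comodules, and it takes the algebra $A$ to ${}_\chi A$. So ${}_\chi A$
is also generated by $C_1$ with relations of degree at most $m$. These relations depend
only on the restriction of $\chi$ to $C_N\ot C_N$. If $\chi'$ has the same restriction,
the identity of $C_1$ thus extends to an isomorphism ${}_\chi A\to{}_{\chi'}A$ of right
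$A$-comodule algebras. This isomorphism has the form $a\mapsto u(a_{(1)})a_{(2)}$, with
$u$ invertible. Its multiplicativity says that $u$ is a gauge transformation, which proves
the claim.

\stage{3} Suppose that Theorem~\ref{main} fails at infinitely many distinct values
$q_1,q_2,\dots$. Take the ultrapower of $\CC$ along a non-principal ultrafilter. It is an
algebraically closed field of characteristic zero with the cardinality of the continuum,
and so is isomorphic to $\CC$. Its element $q=(q_s)$ is not a root of unity, so the
theorem holds for it. The structure constants of $\cO$ are Laurent polynomials, and the
identities defining cocycles and gauge transformations involve only finite sums when
evaluated on basis elements. Hence a sequence of cocycles, or of gauge transformations,
for the $q_s$ defines one for $q$. Passing to a subsequence at the outset, we may assume
that surjectivity fails for every $s$, or that injectivity does.

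In the first case let $\chi_s$ be a cocycle outside our list, and let $\chi=(\chi_s)$.
Some gauge transformation $u$ takes $\chi$ to a cocycle $\chi_{\tau,p}$. Choose $N'$ with
$C_NC_N\subset C_{N'}$. Consider the assertions that $p$ satisfies \eqref{bd}, that $u$ is
invertible on $C_{N'}$, and that it takes $\chi$ to $\chi_{\tau,p}$ on $C_N\ot C_N$. They
amount to finitely many polynomial equations in finitely many quantities. So they hold for
the components $p_s$, $u_s$ and $\chi_s$, for some $s$. Units lift along surjections of
finite dimensional algebras, so $u_s$ extends step by step to an invertible functional on
$\CC_{q_s}[G]$. By the second stage $\chi_s$ is equivalent to $\chi_{\tau,p_s}$, which is
a contradiction.

In the second case we have, for each $s$, two distinct Belavin-Drinfeld pairs with
equivalent cocycles. There are finitely many triples, and a bicharacter is determined by
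finitely many values. So these sequences define two distinct pairs for $q$, again with
equivalent cocycles, and this too is a contradiction.

The theorem therefore fails for only finitely many $q$. By Section~3 these are all roots
of unity, and the proof of Theorem~\ref{main} is complete. \qed

\begin{thebibliography}{99}

\bibitem{BD} A. A. Belavin and V. G. Drinfeld, \emph{Triangle equations and simple Lie
algebras}, Soviet Sci. Rev. Sect. C \textbf{4} (1984), 93--165.

\bibitem{Bi} J. Bichon, \emph{The representation category of the quantum group of a
non-degenerate bilinear form}, Comm. Algebra \textbf{31} (2003), 4831--4851.

\bibitem{Bo} D. W. Boyd, \emph{Kronecker's theorem and Lehmer's problem for polynomials in
several variables}, J. Number Theory \textbf{13} (1981), 116--121.

\bibitem{BG} K. A. Brown and K. R. Goodearl, \emph{Lectures on algebraic quantum groups},
Birkh\"auser, 2002.

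\bibitem{CG} E. Cremmer and J.-L. Gervais, \emph{The quantum group structure associated
with non-linearly extended Virasoro algebras}, Comm. Math. Phys. \textbf{134} (1990),
619--632.

\bibitem{DEN} A. Davydov, P. Etingof and D. Nikshych, \emph{Autoequivalences of tensor
categories attached to quantum groups at roots of $1$}, arXiv:1703.06543.

\bibitem{DMMZ} E. E. Demidov, Yu. I. Manin, E. E. Mukhin and D. V. Zhdanovich,
\emph{Non-standard quantum deformations of $GL(n)$ and constant solutions of the
Yang-Baxter equation}, Progr. Theoret. Phys. Suppl. \textbf{102} (1990), 203--218.

\bibitem{Dr} V. G. Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. \textbf{1}
(1990), 1419--1457.

\bibitem{EK} P. Etingof and D. Kazhdan, \emph{Quantization of Lie bialgebras, I}, Selecta
Math. \textbf{2} (1996), 1--41.

\bibitem{ESS} P. Etingof, T. Schedler and O. Schiffmann, \emph{Explicit quantization of
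dynamical $r$-matrices for finite dimensional semisimple Lie algebras}, J. Amer. Math.
Soc. \textbf{13} (2000), 595--609.

\bibitem{EV} P. Etingof and A. Varchenko, \emph{Exchange dynamical quantum groups}, Comm.
Math. Phys. \textbf{205} (1999), 19--52.

\bibitem{EO} H. Ewen and O. Ogievetsky, \emph{Classification of the $GL(3)$ quantum matrix
groups}, arXiv:q-alg/9412009.

\bibitem{Fr} C. Fronsdal, \emph{Generalization and exact deformations of quantum groups},
arXiv:q-alg/9606020.

\bibitem{FG} C. Fronsdal and A. Galindo, \emph{Deformations of multiparameter quantum
$gl(N)$}, arXiv:q-alg/9505016.

\bibitem{Ge} S. Gelaki, \emph{Hopf $2$-cocycles for certain affine algebraic reductive
groups}, arXiv:2607.18599.

\bibitem{Hai} Ph\`ung H\^o Hai, \emph{On the representation categories of matrix quantum
groups of type $A$}, arXiv:math/0502399.

\bibitem{HK} I. Heckenberger and S. Kolb, \emph{Homogeneous right coideal subalgebras of
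quantized enveloping algebras}, arXiv:1109.3986.

\bibitem{Ho} T. J. Hodges, \emph{Nonstandard quantum groups associated to certain
Belavin-Drinfeld triples}, Contemp. Math. \textbf{214} (1998), 63--70.

\bibitem{IO} A. P. Isaev and O. Ogievetsky, \emph{On quantization of $r$-matrices for
Belavin-Drinfeld triples}, Phys. Atomic Nuclei \textbf{64} (2001), 2126--2130.

\bibitem{JC} A. D. Jacobs and J. F. Cornwell, \emph{Twisting $2$-cocycles for the
construction of new non-standard quantum groups}, arXiv:q-alg/9702028.

\bibitem{Ja} J. C. Jantzen, \emph{Lectures on quantum groups}, Amer. Math. Soc., 1996.

\bibitem{KPS} E. Karolinsky, A. Pianzola and A. Stolin, \emph{Classification of quantum
groups via Galois cohomology}, Comm. Math. Phys. \textbf{377} (2020), 1099--1129.

\bibitem{L1} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem{L2} G. Lusztig, \emph{Study of a $\mathbf Z$-form of the coordinate ring of a
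reductive group}, J. Amer. Math. Soc. \textbf{22} (2009), 739--769.

\bibitem{NT} S. Neshveyev and L. Tuset, \emph{Autoequivalences of the tensor category of
$U_q\mathfrak g$-modules}, Int. Math. Res. Not. (2012), 3498--3508.

\bibitem{NY} S. Neshveyev and M. Yamashita, \emph{Classification of non-Kac compact
quantum groups of $SU(n)$ type}, arXiv:1405.6574.

\bibitem{Ohn} C. Ohn, \emph{Quantum $SL(3,\CC)$'s with classical representation theory},
arXiv:q-alg/9711005.

\bibitem{Re} N. Reshetikhin, \emph{Multiparameter quantum groups and twisted
quasitriangular Hopf algebras}, Lett. Math. Phys. \textbf{20} (1990), 331--335.

\bibitem{Sch} T. Schedler, \emph{Proof of the GGS conjecture}, Math. Res. Lett.
\textbf{7} (2000), 801--826.

\bibitem{Sm} C. J. Smyth, \emph{A Kronecker-type theorem for complex polynomials in
several variables}, Canad. Math. Bull. \textbf{24} (1981), 447--452.

\end{thebibliography}

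\end{document}
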